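\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem*{thmR}{Theorem R}
\newtheorem*{thmS}{Theorem S}
\newtheorem*{thmG}{Theorem G}
\newtheorem*{seclem}{Sector Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}

\newcommand{\T}{\widehat T}
\newcommand{\B}{\mathcal B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathbf i}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Strong renewal and tied-down limits for the Galton board]
{Strong renewal and tied-down limits for the Galton board and other Lorentz gases in a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the collision map of a finite horizon Lorentz gas in a weak but otherwise arbitrary potential. Regular variation of its return sequence, with any index in $(0,1)$, is shown to imply the strong renewal theorem, Krickeberg mixing and the unaveraged functional limit theorem for tied-down occupation times. For power-like potentials we compute the mixing rate. In particular, the Galton board with a smooth summit and large energy is ergodic, mixes at the exact rate $n^{-3/4}$ and satisfies a local limit theorem.
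\end{abstract}

\subjclass[2020]{37A40, 37C83, 60F17, 60K05}
\keywords{Infinite ergodic theory, strong renewal theorem, Krickeberg mixing, tied-down Mittag-Leffler process, local limit theorem, Lorentz gas, Galton board}
\maketitle

\section*{\S0 Introduction}

\subsection*{Overview}
Aaronson and Sera \cite{AS} identified the scaling limit of the occupation time process of an infinite ergodic transformation, conditioned to be in a fixed set at the final time $n$. For a pointwise dual ergodic transformation with $\g$-regularly varying return sequence it is the tied-down Mittag-Leffler process, provided that one averages over $n$. For individual $n$ they need a Gibbs-Markov induced map and the operator strong renewal theorem. When $\g\le\frac12$ the latter can fail, even for renewal shifts.

Here we prove the unaveraged theorem for a particle moving among periodic scatterers in a non-periodic potential. The classical example is the Galton board, for which $\g=\frac14$. Such a system is not a group extension, and it comes with no induced map whose return times are known. We show that time reversal symmetry forces its return probabilities to vary smoothly, whatever the potential (Theorem R). As a result the threshold $\g=\frac12$ plays no role (Theorem S). For power-like potentials we obtain exact asymptotics (Theorem G).

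\subsection*{Lorentz gases in a potential}
Fix finitely many disjoint, closed, convex scatterers in $\mathbb T^2$, with $C^3$ boundaries of positive curvature. We assume \emph{finite horizon}: every line in $\R^2$ meets the interior of a lifted scatterer. Let $(M,\mu,\tau)$ be the Sinai billiard map of this table, where $\mu$ is the probability proportional to $\cos\varphi\,dr\,d\varphi$.

Let $d\in\{1,2\}$ and lift the table to the tube or plane $\R^d\times\mathbb T^{2-d}$. The collision space is $X=M\times\Z^d$, and $X_j:=M\times\{j\}$ is the $j$th \emph{cell}. With no potential, the collision map is $(x,j)\mapsto(\tau x,j+\kappa(x))$, where $\kappa$ is bounded and $\mu(\kappa)=0$. The diffusion matrix
$$\Sigma:=\sum_{n\in\Z}\mu\big(\kappa\otimes\kappa\circ\tau^n\big)$$
is positive definite \cite{BSC}. When $d=1$ we write $\Sigma=\sigma^2$.

Now let the particle obey $\ddot q=-\nabla V(q)$ between elastic collisions, where $V$ is $C^3$ and the energy $E$ exceeds $V$ everywhere. Its speed is
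$$v:=\sqrt{2(E-V)}.$$
Let $\e$ be the supremum of the absolute values of the partial derivatives of $\log v$ of orders $1,2,3$. The potential is \emph{weak} if $\e\le\e_0$, where $\e_0>0$ depends only on the table and is fixed in \S3. It is \emph{flat at infinity} if these derivatives tend to $0$ at infinity. A weak potential need not be bounded, periodic or flat at infinity.

The collision map $T:X\to X$ is invertible mod $0$ and preserves the Liouville measure $dm=v\,d(\mu\times\#)$. Put $w_j:=m(X_j)$. Then
\begin{equation}\label{w}
w_i/w_j=e^{O(\e|i-j|)}.
\end{equation}
The involution $\varphi\mapsto-\varphi$ preserves $m$ and each cell, and conjugates $T$ to $T^{-1}$. Hence
\begin{equation}\tag{REV}\label{REV}
m(X_j\cap T^{-1}X_i)=m(X_i\cap T^{-1}X_j).
\end{equation}

We write $C^1_c$ for the $C^1$ functions supported on finitely many cells, and $\mathcal R$ for the bounded, a.e.\ continuous functions supported on finitely many cells.

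\subsection*{Return probabilities and the conductance walk}
Set
$$u_n:=\frac{m(X_0\cap T^{-n}X_0)}{w_0^2},\qquad a(n):=\sum_{k=0}^{n-1}u_k .$$
For $g:\Z^d\to\mathbb C$ let $\nabla g_j:=(g_{j+e_k}-g_j)_{k=1}^d$, and for $s>0$ let
$$\E(g):=\sum_jw_j|\nabla g_j|^2,\qquad \|g\|_s^2:=s\sum_jw_j|g_j|^2+\E(g),$$
$$\Lambda_s(i):=\sup\{|g_i|^2:\ \|g\|_s\le1\},\qquad\Lambda_s:=\Lambda_s(0).$$
The \emph{conductance walk} is the nearest neighbour walk on $\Z^d$ with conductance $w_j$ on each edge $\{j,j+e_k\}$. As $s\downarrow0$, $1/\Lambda_s$ decreases to the capacity of the origin, so this walk is recurrent iff $\Lambda_s\to\infty$. For $d=1$ this means $\sum_{j>0}w_j^{-1}=\sum_{j<0}w_j^{-1}=\infty$.

Throughout, $x_n\ll y_n$ means $x_n=O(y_n)$, and $x_n\asymp y_n$ means $x_n\ll y_n\ll x_n$.

\subsection*{Occupation time processes}
We use the notation of \cite{AS}. The spaces $D_{\uparrow,1}$ and $D_{\uparrow,\infty}$ consist of the non-negative, non-decreasing, right continuous paths on $[0,1]$ and $[0,\infty)$, with the $J_1$ topology. For $f\ge0$,
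$$S_nf:=\sum_{k=0}^{n-1}f\circ T^k,\qquad\Psi_{n,f}(t):=\frac{S_{\lfloor nt\rfloor}f}{a(n)}.$$
The \emph{Mittag-Leffler process} $\mathfrak m_\g$ is the inverse of the $\g$-stable subordinator, normalized by $\mathbb E(\mathfrak m_\g(1))=1$. If $G$ is its last point of increase before time $1$, the \emph{tied-down Mittag-Leffler process} is $\mathfrak w_\g(t):=G^{-\g}\mathfrak m_\g(Gt)$, $0\le t\le1$. Both are continuous and start at $0$. So for non-decreasing processes, convergence to them in law follows from convergence of the finite dimensional distributions \cite[Theorem VI.3.37]{JS}.

\subsection*{Earlier work}
For aperiodic renewal sequences, the strong renewal theorem is due to Garsia and Lamperti \cite{GL} when $\g>\frac12$. For $\g\le\frac12$ it depends on local properties of the lifetime distribution \cite{Do,CaD}. The operator versions in \cite{MT,Go} likewise start from an induced map with a spectral gap and from estimates on its return time. They are the input for the unaveraged part of \cite[Theorem U]{AS}.

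For the periodic Lorentz gas, the local limit theorem is due to Sz\'asz and Varj\'u \cite{SV}, and limit laws for occupation times to Dolgopyat, Sz\'asz and Varj\'u \cite{DSV1}, who also treated compactly supported perturbations \cite{DSV2}. See \cite{DL} for a recent account of what is known without periodicity.

For the Galton board, Chernov and Dolgopyat \cite{CD} proved recurrence and found the limit laws of the rescaled speed and position. Dolgopyat and N\'andori \cite{DN} proved mixing for global observables, that is, observables with an infinite volume average. To our knowledge, neither a local limit theorem nor the asymptotics of $m(A\cap T^{-n}B)$ for bounded sets $A,B$ has been obtained for it.

\section*{\S1 Results}

\begin{thmR}[return probabilities]
Suppose that the potential is weak.
\begin{enumerate}
\item[(i)] We have $a(n)\asymp\Lambda_{1/n}$ and
$$u_n\ll\frac{a(n)}n,\qquad|u_{n+1}-u_n|\ll\frac{a(n)}{n^2}.$$
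\item[(ii)] For $\phi,\psi\in C^1_c$,
$$\int_X\phi\cdot\psi\circ T^n\,dm=u_n\,m(\phi)m(\psi)+O\Big(\frac{\sqrt{a(n)}}n\Big).$$
\item[(iii)] If the conductance walk is transient, then $T$ is totally dissipative. If it is recurrent, then $T$ is conservative, ergodic and rationally ergodic, with return sequence $a(n)$.
\end{enumerate}
\end{thmR}

\begin{thmS}[strong renewal and tied-down limits]
Suppose that the potential is weak and that $a(n)$ is $\g$-regularly varying with $0<\g<1$. Then
\begin{equation}\tag{SRT}\label{SRT}
u_n\sim\frac{\g a(n)}n,
\end{equation}
and for all $\phi,\psi,f\in\mathcal R$ with $f\ge0$, and all bounded continuous $\Theta:D_{\uparrow,1}\to\R$,
\begin{equation}\tag{TD}\label{TD}
\frac1{u_n}\int_X\phi\cdot\Theta(\Psi_{n,f})\cdot\psi\circ T^n\,dm\xrightarrow[n\to\infty]{}m(\phi)m(\psi)\,\mathbb E\big(\Theta(m(f)\mathfrak w_\g)\big).
\end{equation}
Moreover, for every non-negative $f\in L^1(m)$, $\Psi_{n,f}$ converges in law in $D_{\uparrow,\infty}$ to $m(f)\mathfrak m_\g$, under every $m$-absolutely continuous probability.
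\end{thmS}

Put
$$Z_n:=\sum_{j\in\Z^d}w_j\exp\Big(-\frac{\Sigma^{-1}j\cdot j}{2n}\Big).$$

\begin{thmG}[Gaussian local limits]
Suppose that the potential is weak and flat at infinity, and that
$$w_j\sim\omega(j/|j|)\,b(|j|)\quad\text{as }|j|\to\infty,$$
where $\omega$ is positive and continuous on the unit sphere and $b$ is $\beta$-regularly varying with $-d<\beta<2-d$. Then
$$u_n\sim1/Z_n,$$
and Theorem S applies with $\g=1-\frac{d+\beta}2$.

If $d=1$, then for $\phi\in C^1_c$ and $A>0$ there are $\delta_n\to0$ such that
\begin{equation}\tag{LLT}\label{LLT}
\Big|Z_n\int_X\phi\cdot\psi\circ T^n\,dm-m(\phi)m(\psi)\,e^{-i^2/2\sigma^2n}\Big|\le\delta_n\,w_i\,\|\psi\|_{C^1}
\end{equation}
whenever $|i|\le A\sqrt n$ and $\psi\in C^1_c$ is supported on $X_i$.
\end{thmG}

\subsection*{Remarks}
(i) With $\Theta\equiv1$, \eqref{TD} is mixing in the sense of Hopf and Krickeberg. In general it is the counterpart of the last assertion of \cite[Theorem U]{AS}, in the integrated form suited to invertible maps.

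(ii) By Karamata's theorem, \eqref{SRT} implies that $a(n)$ is $\g$-regularly varying. So this hypothesis of Theorem S is also necessary.

(iii) Time is counted in collisions. We do not treat the flow.

\subsection*{Examples: the Galton board}
Let $d=1$, $\mathsf g>0$, and let $V$ be any $C^3$ potential on $\R\times\mathbb T$ with
$$V(x,y)=-\mathsf g|x|\qquad\text{for }|x|\ge1 .$$
This describes two Galton boards joined at a smooth summit. If the table and $V$ are even in $x$, folding at $x=0$ gives one board with a reflecting lid. The field is then constant except in a layer at the top; our method needs this smoothing.

For large $E$ the derivatives of $\log v$ are $O(1/(E+\mathsf g|x|))$, so the potential is weak and flat at infinity. Since $w_j\sim\sqrt{2\mathsf g|j|}$, we have $\beta=\frac12$ and $\g=\frac14$. Thus $T$ is conservative and ergodic, and for bounded sets $A,B$ of positive measure with null boundaries,
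$$m(A\cap T^{-n}B)\sim\frac{m(A)\,m(B)}{\sqrt{2\mathsf g}\;\Gamma(\frac34)\,(2\sigma^2n)^{3/4}}.$$
The constant depends neither on $E$ nor on the shape of the summit. Occupation time processes converge to multiples of $\mathfrak m_{1/4}$. Tied down at time $n$, they converge to multiples of $\mathfrak w_{1/4}$, the local time of the Bessel bridge of dimension $\frac32$ (see \cite[\S6]{AS}).

\subsection*{Examples: every index}
Let $L$ be large. In the tube, $v=(L^2+x^2)^{\frac12-\g}$ gives any prescribed $\g\in(0,1)$. In the plane, the attracting potential $V=-(L^2+|q|^2)^{-\alpha/2}$ at energy $0$ gives $\g=\alpha/4$, for $0<\alpha<4$.

\subsection*{Outline of proofs}
We split a density into its cell averages and a remainder, following the projection method of Zwanzig and Mori \cite{Zw,Mo}.
\begin{itemize}
\item In \S2 we show that the dynamics of the remainder decays exponentially.
\item In \S3 we eliminate the remainder. By \eqref{REV}, the resulting equation for the cell averages is in divergence form with no drift term. The Sector Lemma shows that it is elliptic.
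\item In \S4 we deduce that $\sum u_nz^n$ continues analytically past the unit circle, except for a sector at $z=1$. This gives Theorem R.
\item Theorem S follows by the method of moments (\S5), and Theorem G by a scaling argument (\S6).
\end{itemize}
Sector conditions are a familiar tool for non-reversible Markov processes \cite{Va,Ma}. The facts about billiards that we use are collected in Proposition 1, which is derived from \cite{DZ,DPZ} in \S7.

\section*{\S2 Decay of the orthogonal dynamics}

In this section and the next, constants depend only on the table.

The transfer operator of $(X,m,T)$ is $\T h=h\circ T^{-1}$. We identify a function $h$ on $X$ with the sequence $(h_j)$ of its restrictions to the cells, each a function on $M$. Then $(\T h)_i=\sum_j\T_{ij}h_j$. A superscript $\circ$ marks objects of the periodic gas, for which $v\equiv1$. For $t\in(\R/2\pi\Z)^d$ let
$$L_t:=\sum_ke^{-\ii t\cdot k}\,\T^\circ_{k0},\qquad\text{that is,}\quad L_th=(e^{-\ii t\cdot\kappa}h)\circ\tau^{-1}.$$

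We work on a Banach space $(\B,\|\cdot\|)$ with a weaker seminorm $|\cdot|_*\le\|\cdot\|$. For sequences in $\B$ we write $\|h\|_\infty:=\sup_j\|h_j\|$ and $|h|_{*,\infty}:=\sup_j|h_j|_*$.

A number or operator attached to the cell $j$ is called \emph{close} to its periodic counterpart if their difference
\begin{itemize}
\item tends to $0$ as $\e\to0$, uniformly in $j$ and in the potential; and
\item tends to $0$ as $|j|\to\infty$, if the potential is flat at infinity.
\end{itemize}
Differences of operators are measured here from $\|\cdot\|$ to $|\cdot|_*$.

\begin{prop}\label{facts}
There are a completion $\B$ of $C^1(M)$, a seminorm $|\cdot|_*\le\|\cdot\|$ and constants $C,R>0$ and $\varsigma\in(0,1)$ with the following properties.
\begin{enumerate}
\item[(B1)] We have $|\mu(h)|\le C|h|_*$. Multiplication by $f\in C^1(M)$ is bounded by $C\|f\|_{C^1}$ for both $\|\cdot\|$ and $|\cdot|_*$.
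\item[(B2)] For small $\e$, each $\T_{ij}$ acts on $\B$, is bounded by $C$ for both $\|\cdot\|$ and $|\cdot|_*$, vanishes when $|i-j|>R$, and is close to $\T^\circ_{ij}$.
\item[(B3)] For each $N\ge1$, if $\e$ is small enough (depending on $N$), then
$$\|\T^Nh\|_\infty\le C\varsigma^N\|h\|_\infty+C^N|h|_{*,\infty}.$$
\item[(B4)] The operators $L_t$ $(t\ne0)$ and $L_0-\mu(\cdot)1$ have spectral radius less than $1$ on $\B$.
\end{enumerate}
\end{prop}

Let $m_j(h):=\mu(v_jh)$, the integral over $X_j$. We regard scalar sequences as functions which are constant on cells, and define
$$(\Pi h)_j:=\frac{m_j(h_j)}{w_j},\qquad Q:=I-\Pi,\qquad K:=Q\T .$$
Since $\|v_j/w_j-1\|_{C^1}$ is close to $0$, the blocks of $\Pi$ are close to those of $\Pi^\circ$. Also $\|\Pi h\|_\infty\le C|h|_{*,\infty}$.

Closeness passes to products of operators bounded for both $\|\cdot\|$ and $|\cdot|_*$, because $AB-A^\circ B^\circ=A(B-B^\circ)+(A-A^\circ)B^\circ$. In particular, for each fixed $n$ the blocks of $K^n$ are close to those of $(K^\circ)^n$.

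\begin{lem}\label{decay}
There are $C>0$ and $\rho<1$ such that, for small $\e$,
$$\|K^nh\|_\infty\le C\rho^n\|h\|_\infty\qquad\forall\ n\ge0 .$$
\end{lem}

\begin{proof}
\P1 \emph{The periodic gas.} Suppose that $|z|\le1$ and $(t,z)\ne(0,1)$. By (B4), $I-zL_t$ is invertible. Put
$$r(t,z):=\mu\big((I-zL_t)^{-1}1\big).$$
The operator $L_t$ is unitary on $L^2(\mu)$. So for $|z|<1$ we have $r(t,z)=\int(1-z\lambda)^{-1}d\nu_t(\lambda)$, where $\nu_t$ is a probability on the unit circle. Hence, using continuity when $|z|=1$,
\begin{equation}\label{herg}
\Re r(t,z)\ge\tfrac12 .
\end{equation}

The operator $K^\circ$ is a convolution with symbol $K_t=L_t-\mu(L_t\,\cdot)1$. Thus $I-zK_t$ is a rank one perturbation of $I-zL_t$. It is invertible because
$$1+z\mu\big(L_t(I-zL_t)^{-1}1\big)=r(t,z)\ne0 .$$
It is also invertible for $(t,z)=(0,1)$, by (B4). So every $K_t$ has spectral radius less than $1$. By continuity and compactness, $\sup_t\|K_t^n\|$ decays exponentially.

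The blocks of $(K^\circ)^n$ are the Fourier coefficients of $t\mapsto K_t^n$, and each row has at most $(2Rn+1)^d$ nonzero blocks. This proves the lemma for $K^\circ$, with some rate $\rho_0<1$.

\P2 \emph{Perturbation.} We argue in the manner of Keller and Liverani \cite{KL}. Fix $N$ with $C\varsigma^N\le\frac14$ in (B3). Since
$$K^N=\T^N-\sum_{k=0}^{N-1}\T^{N-1-k}\,\Pi\,\T K^k,$$
there is a constant $B$ such that $\|K^Nh\|_\infty\le\frac14\|h\|_\infty+B|h|_{*,\infty}$ for small $\e$. Iterating,
$$\|K^{kN}h\|_\infty\le4^{-k}\|h\|_\infty+B\sum_{l=0}^{k-1}4^{-(k-1-l)}|K^{lN}h|_{*,\infty}.$$
By \P1 and closeness, $|K^{lN}h|_{*,\infty}\le(C\rho_0^{lN}+o(1))\|h\|_\infty$ as $\e\to0$, for each $l$. Choosing first $k$ large and then $\e$ small, we obtain $\|K^{kN}h\|_\infty\le\frac12\|h\|_\infty$. The lemma follows.
\end{proof}

\section*{\S3 The master equation and the Sector Lemma}

\subsection*{The master equation}
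For a sequence $h$ in $\B$ and a scalar sequence $g$, put $\langle h,g\rangle:=\sum_jm_j(h_j)\overline{g_j}$.

A \emph{field} is a map $\xi:\Z^d\to\mathbb C^d$, viewed as a function on the oriented edges of $\Z^d$. For $|i-j|\le R$ choose a lattice path from $j$ to $i$, in a translation invariant way, and let $\xi[j,i]$ be the signed sum of $\xi$ along it. Thus $(\nabla g)[j,i]=g_i-g_j$. Define
\begin{align*}
(J\xi)_i&:=\sum_j\xi[j,i]\,\T_{ij}1,\\
\mathcal F(h,\eta)&:=\sum_{i,j}m_i(\T_{ij}h_j)\,\overline{\eta[j,i]},\\
\mathcal S(\xi,\eta)&:=\frac12\sum_{i,j}m(X_j\cap T^{-1}X_i)\,\xi[j,i]\,\overline{\eta[j,i]}.
\end{align*}
For finitely supported $g'$ we have
\begin{equation}\label{ids}
\begin{gathered}
J\nabla g=g-\T g,\qquad\mathcal F(h,\nabla g')=\langle\T h-h,g'\rangle,\\
\mathcal S(\nabla g,\nabla g')=\langle g-\T g,g'\rangle .
\end{gathered}
\end{equation}
The first identity holds because $\T1=1$, and the second because $\T$ preserves integrals. In the third, the right side equals $\sum_{i,j}m(X_j\cap T^{-1}X_i)(g_i-g_j)\overline{g'_i}$, which we symmetrize using \eqref{REV}.

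For $|z|<1/\rho$ set
\begin{align*}
\mathcal A_z(\xi,\eta)&:=z\,\mathcal S(\xi,\eta)+z^2\,\mathcal F\big((I-zK)^{-1}QJ\xi,\eta\big),\\
\mathcal D_z(g,g')&:=(1-z)\langle g,g'\rangle+\mathcal A_z(\nabla g,\nabla g').
\end{align*}
Suppose that $h$ is a bounded sequence in $\B$, that $(I-z\T)h=\phi$, and that $g:=\Pi h$. We claim that
\begin{align}
h&=g+(I-zK)^{-1}Q(\phi-zJ\nabla g),\tag{M1}\label{M1}\\
\mathcal D_z(g,g')&=\langle\phi,g'\rangle+z\,\mathcal F\big((I-zK)^{-1}Q\phi,\nabla g'\big)\tag{M2}\label{M2}
\end{align}
for all finitely supported $g'$.

Indeed, applying $Q$ to the equation gives $(I-zK)Qh=Q\phi+zQ\T g$. Since $Q\T g=-QJ\nabla g$, this is \eqref{M1}. Pairing the equation with $g'$, and using $\langle Qh,g'\rangle=0$ and \eqref{ids}, gives
$$(1-z)\langle g,g'\rangle+z\,\mathcal S(\nabla g,\nabla g')-z\,\mathcal F(Qh,\nabla g')=\langle\phi,g'\rangle .$$
Substituting $Qh=h-g$ from \eqref{M1} yields \eqref{M2}.

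\subsection*{The coefficients}
Define $d\times d$ matrices $A_z(i,j)$ by
$$\mathcal A_z(\xi,\eta)=\sum_{i,j}\sqrt{w_iw_j}\;A_z(i,j)\xi_j\cdot\overline{\eta_i}.$$
For the periodic gas, $A^\circ_z$ is a convolution. Let $\widehat A_z(t):=\sum_kA^\circ_z(k,0)e^{-\ii t\cdot k}$ be its symbol, and let $\zeta(t):=(e^{\ii t_k}-1)_{k=1}^d$ be the symbol of $\nabla$.

\begin{lem}\label{coef}
There are $r_1>1$ and $\theta<1$ such that the following hold for small $\e$.
\begin{enumerate}
\item[(a)] For $|z|\le r_1$,
$$\big\|\big((I-zK)^{-1}\big)_{ij}\big\|\le C\theta^{|i-j|}\sqrt{w_j/w_i},\qquad|A_z(i,j)|\le C\theta^{|i-j|},$$
and $z\mapsto A_z$ is an analytic family of bounded operators on $\ell^2(\Z^d,\mathbb C^d)$.
\item[(b)] For each $k$, $A_z(j+k,j)$ is close to $A_z^\circ(k,0)$, uniformly in $|z|\le r_1$. Moreover $\sup_{|z|\le r_1}\|A_z-A_z^\circ\|_{\ell^2\to\ell^2}\to0$ as $\e\to0$.
\item[(c)] If $|z|\le1$ and $(t,z)\ne(0,1)$, then
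$$\Re\big(1-z+\widehat A_z(t)\zeta(t)\cdot\overline{\zeta(t)}\big)>0 .$$
\item[(d)] $\widehat A_1(0)=\frac12\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Take $r_1=\rho^{-1/2}$ and expand $(I-zK)^{-1}=\sum z^nK^n$. The $n$th term contributes only to entries with $|i-j|\le C(n+1)$. By Lemma \ref{decay} and \eqref{w}, its contribution, with the ratios of weights included, is at most $C(\rho r_1e^{C\e})^n$. This is exponentially small for small $\e$.

(b) The contribution of the $n$th term to $A_z(i,j)$ is a finite sum of terms
$$\pm z^{n+2}(w_iw_j)^{-1/2}\,m_{i'}\big(\T_{i'l}(K^nQ)_{ll'}\T_{l'j'}1\big),$$
with all indices within $C(n+1)$ of $j$. Each is close to its periodic counterpart, and so is the contribution of $\mathcal S$. The series converges uniformly, which gives the first claim. The second follows from the first, (a) and the Schur test.

(c) For the periodic gas, take $\phi_j=e^{\ii t\cdot j}$ and $h_j=e^{\ii t\cdot j}(I-zL_t)^{-1}1$. Then $Q\phi=0$ and $g_j=r(t,z)e^{\ii t\cdot j}$. Equation \eqref{M2} with $g'=1_{\{0\}}$ reads
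$$\big(1-z+\widehat A_z(t)\zeta(t)\cdot\overline{\zeta(t)}\big)\,r(t,z)=1 .$$
Now use \eqref{herg}.

(d) For a constant field $\xi\in\R^d$, $J^\circ\xi$ equals $L_0(\xi\cdot\kappa)$ in every cell. This function has mean zero, and $K^\circ$ acts as $L_0$ on constant sequences of mean zero. Pair with a field equal to $\eta\in\R^d$ on a large box and zero elsewhere, and divide by the volume of the box. In the limit,
$$\widehat A_1(0)\xi\cdot\eta=\tfrac12\mu\big((\xi\cdot\kappa)(\eta\cdot\kappa)\big)+\sum_{n\ge1}\mu\big((\xi\cdot\kappa)\,(\eta\cdot\kappa)\circ\tau^n\big).$$
By time reversal, $(\kappa\circ\tau^n)_{n\in\Z}$ and $(-\kappa\circ\tau^{-n})_{n\in\Z}$ have the same law. So the $n$th correlation equals the $(-n)$th, and the right side is $\frac12\Sigma\xi\cdot\eta$.
\end{proof}

\begin{seclem}
There are $\e_0,c,C>0$, $\vartheta\in(0,\frac\pi4)$ and $r_0\in(1,r_1)$ with the following property. Let
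$$\Delta:=\{z:\ |z|<r_0,\ z\ne1,\ |\arg(1-z)|<\tfrac\pi2+\vartheta\}.$$
If $\e\le\e_0$, $z\in\Delta$ and $s=|1-z|$, then for all $g,g'\in\ell^2(w)$,
$$|\mathcal D_z(g,g')|\le C\|g\|_s\|g'\|_s,\qquad|\mathcal D_z(g,g)|\ge c\|g\|_s^2 .$$
\end{seclem}

\begin{proof}
The upper bound follows from Lemma \ref{coef}(a).

\P1 \emph{Near $z=1$.} For $x,y\in\mathbb C^2$ write $x\wedge y:=x_1y_2-x_2y_1$; when $d=1$ put $x\wedge y:=0$. Consider $\Re(\widehat A_1(t)x\cdot\bar x)$ for $|x|=1$. It is positive when $t=0$, by Lemma \ref{coef}(d). It is also positive when $t\ne0$ and $\zeta(t)\wedge x=0$, by Lemma \ref{coef}(c), since $x$ is then a multiple of $\zeta(t)$. By compactness there are $c_1,C_1>0$ with
$$\Re\big(\widehat A_1(t)x\cdot\bar x\big)\ge2c_1|x|^2-C_1|\zeta(t)\wedge x|^2\qquad\forall\ t,x .$$
By Plancherel's theorem, in unweighted $\ell^2$,
$$\Re(A_1^\circ\xi,\xi)\ge2c_1\|\xi\|^2-C_1\|\operatorname{curl}\xi\|^2,$$
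where $\operatorname{curl}\xi$ is the sum of $\xi$ around unit squares, and is $0$ when $d=1$.

Take $\xi_j=\sqrt{w_j}\,\nabla g_j$, so that $\|\xi\|^2=\E(g)$. Since $\operatorname{curl}\nabla g=0$, \eqref{w} gives $\|\operatorname{curl}\xi\|\le C\e\|\xi\|$. By Lemma \ref{coef}(a),(b), there is $s_0>0$ such that, for small $\e$ and $|1-z|\le s_0$,
$$c_1\E(g)\le\Re\mathcal A_z(\nabla g,\nabla g)\le|\mathcal A_z(\nabla g,\nabla g)|\le C\E(g).$$
Hence $|\arg\mathcal A_z(\nabla g,\nabla g)|\le\frac\pi2-2\vartheta$ for some $\vartheta>0$. If also $|\arg(1-z)|<\frac\pi2+\vartheta$, the two terms of $\mathcal D_z(g,g)$ make an angle of at most $\pi-\vartheta$. The modulus of their sum is then at least $\sin(\vartheta/2)$ times the sum of their moduli. This is the lower bound.

\P2 \emph{Away from $z=1$.} By Lemma \ref{coef}(c) and compactness, there are $r_0>1$ and $c_2>0$ such that the symbol of $\mathcal D^\circ_z$ has real part at least $2c_2$ whenever $|z|\le r_0$ and $|1-z|\ge s_0$. Put $\tilde g=\sqrt w\,g$. By \eqref{w}, $\|\sqrt w\,\nabla g-\nabla\tilde g\|\le C\e\|\tilde g\|$. Together with Lemma \ref{coef}(b), this gives for small $\e$
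$$\Re\mathcal D_z(g,g)\ge\Re\mathcal D_z^\circ(\tilde g,\tilde g)-c_2\|\tilde g\|^2\ge c_2\|\tilde g\|^2\ge c\|g\|_s^2 .\qedhere$$
\end{proof}

From now on $\e\le\e_0$, and constants may depend on the potential.

\section*{\S4 Return probabilities}

Let $z\in\Delta$ and $s=|1-z|$. By the Sector Lemma and the Lax-Milgram theorem, each antilinear functional of norm at most $B$ with respect to $\|\cdot\|_s$ equals $\mathcal D_z(g,\cdot)$ for a unique $g\in\ell^2(w)$, and $\|g\|_s\le B/c$. The forms $\mathcal D_z$ define an analytic family of invertible operators on $\ell^2(w)$. So $g$ is analytic in $z$ if the functional is.

Let $G_z$ be the solution of
\begin{equation}\label{green}
\mathcal D_z(G_z,g')=\overline{g'_0}\qquad\forall\ g'\in\ell^2(w).
\end{equation}
The functional on the right has norm $\Lambda_s^{1/2}$. Hence, uniformly on $\Delta$,
\begin{equation}\label{Gbd}
\|G_z\|_s^2\asymp\Lambda_s,\qquad|G_z(0)|\asymp\Lambda_s,\qquad|G_z(i)|\le C\sqrt{\Lambda_s(i)\Lambda_s},
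\end{equation}
where the middle estimate comes from taking $g'=G_z$.

\begin{prop}\label{res}
We have
$$G_z(i)=\sum_{n\ge0}q_n(i)z^n\quad(|z|<1),\qquad q_n(i):=\frac{m(X_0\cap T^{-n}X_i)}{w_0w_i}.$$
The operator function $\mathsf T_{ij}(z):=\sum_nz^n(\T^n)_{ij}$ extends analytically to $\Delta$, and
$$\big\|\mathsf T_{ij}(z)-G_z(i)\,m_j(\cdot)1\big\|\le C_j\Big(\Lambda_s(i)^{1/2}+w_i^{-1/2}\Lambda_s^{1/2}\Big),$$
where $C_j$ does not depend on $i$ or $z$.
\end{prop}

\begin{proof}
Place $\phi\in\B$ in the cell $j$. For small $|z|$, the sequence $h=\sum z^n\T^n\phi$ is bounded and $g=\Pi h\in\ell^2(w)$, by (B2) and \eqref{w}. So $g$ is the solution of \eqref{M2}, and $h$ is given by \eqref{M1}. These two equations define the analytic extension to $\Delta$. For $j=0$ and $\phi=1/w_0$, \eqref{M2} is \eqref{green}. This proves the first assertion.

Now let $\|\phi\|\le1$. The right side of \eqref{M2} is
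$$m_j(\phi)\overline{g'_0}+m_j(\phi)\overline{(g'_j-g'_0)}+z\,\mathcal F\big((I-zK)^{-1}Q\phi,\nabla g'\big).$$
By Lemma \ref{coef}(a) and the Cauchy-Schwarz inequality, the last two terms are at most $C_j\E(g')^{1/2}$. Therefore $\|g-m_j(\phi)G_z\|_s\le C_j$. Since $\Lambda_s$ is bounded below on $\Delta$, it follows that
$$|g_i-m_j(\phi)G_z(i)|\le C_j\Lambda_s(i)^{1/2},\qquad\E(g)\le C_j\Lambda_s .$$
Finally, by \eqref{M1} and Lemma \ref{coef}(a),
$$\|h_i-g_i\|\le w_i^{-1/2}\Big(C_j+C\sum_k\theta^{|i-k|}\sqrt{w_k}\,|\nabla g_k|\Big)\le C_jw_i^{-1/2}\Lambda_s^{1/2}.\qedhere$$
\end{proof}

Write $U(z):=G_z(0)=\sum u_nz^n$. For fixed $i$ we have $|g_i-g_0|\le C_i\E(g)^{1/2}$ for every $g$. So $\Lambda_s(i)\le C_i\Lambda_s$ and $|G_z(i)-U(z)|\le C_i\Lambda_s^{1/2}$, whence
\begin{equation}\label{loc}
\big\|\mathsf T_{ij}(z)-U(z)\,m_j(\cdot)1\big\|\le C_{ij}\Lambda_s^{1/2}\qquad(z\in\Delta).
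\end{equation}

We pass to Taylor coefficients with the contour of Flajolet and Odlyzko \cite{FO}.

\begin{lem}\label{transfer}
Let $F(z)=\sum F_nz^n$ be analytic on $\Delta$, with values in a Banach space. Suppose that $\|F(z)\|\le|1-z|^p\chi(|1-z|)$, where $p\in\{0,1\}$ and $\chi$ is non-increasing. Then
$$\|F_n\|\le Cn^{-1-p}\chi(1/n)\qquad(n\ge n_0),$$
where $C$ and $n_0$ depend only on $\Delta$.
\end{lem}

\begin{proof}
Use Cauchy's formula on the contour in $\Delta$ made of an arc of $|1-z|=1/n$, two segments with $\arg(1-z)=\pm\frac{\pi+\vartheta}2$, and an arc of $|z|=\frac{1+r_0}2$. On this contour $\chi(|1-z|)\le\chi(1/n)$. On the small arc $|z|^{-n-1}$ is bounded, on the segments it is at most $e^{-cn|1-z|}$, and on the large arc it is exponentially small. Integrating gives the bound.
\end{proof}

\subsection*{Proof of Theorem R}
\P1 \emph{Parts (i) and (ii).} Put $u_{-l}=u_l$. By the Cauchy-Schwarz inequality, for every $k\ge0$,
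$$\sum_{|l|<n}(n-|l|)u_{k+l}=\frac1{w_0^2}\int S_n1_{X_0}\cdot(S_n1_{X_0})\circ T^k\,dm\le\frac1{w_0^2}\int(S_n1_{X_0})^2dm\le2na(n).$$
So $\sum_{0\le l\le n/2}u_{k+l}\le4a(n)$. Summing over blocks gives $U(1-\frac1n)\ll a(n)$, and the reverse bound is immediate. By \eqref{Gbd},
$$a(n)\asymp U(1-\tfrac1n)\asymp\Lambda_{1/n}.$$
Lemma \ref{transfer}, applied to $U(z)$ and $(1-z)U(z)$, gives the rest of (i). Applied to \eqref{loc}, it gives
\begin{equation}\label{op}
\big\|(\T^n)_{ij}-u_n\,m_j(\cdot)1\big\|\le C_{ij}\frac{\sqrt{a(n)}}n .
\end{equation}
This implies (ii), by (B1).

\P2 \emph{The transient case.} If $\Lambda_s$ is bounded, then \eqref{Gbd} and \eqref{loc} show that $\sum_nm(X_j\cap T^{-n}X_j)<\infty$ for every $j$. So $T$ is totally dissipative.

\P3 \emph{The recurrent case.} Now $U(z)\to\infty$ as $z\uparrow1$. For real $f\in C^1_c$ put $S^zf:=\sum_kz^kf\circ T^k$. Let $\phi\in C_c^1$ be a probability density and $dP:=\phi\,dm$. By \eqref{loc}, as $z\uparrow1$,
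\begin{align*}
\int S^zf\,dP&=U(z)m(f)+O\big(U(z)^{1/2}\big),\\
\int(S^zf)^2dP&=2m\big(f\,\mathsf T(z)(f\,\mathsf T(z^2)\phi)\big)-m\big(f^2\,\mathsf T(z^2)\phi\big)\\
&=2U(z)U(z^2)m(f)^2+O\big(U(z)^{3/2}\big).
\end{align*}
Since $U(z^2)\le U(z)$, the Paley-Zygmund inequality gives
\begin{equation}\label{PZ}
\liminf_{z\uparrow1}P\big(S^z1_{X_0}\ge\tfrac13w_0U(z)\big)\ge\tfrac18 .
\end{equation}
The densities $\phi$ are $L^1$-dense among all probability densities. So a set which has probability at least $\frac18$ for every such $P$ has full measure. By \eqref{PZ}, this applies to the set where $S_n1_{X_0}\to\infty$. Thus $T$ is conservative, by Maharam's recurrence theorem \cite[\S1.1]{A}.

Suppose that $m(f)=0$. By Hopf's ratio theorem, $S_nf/S_n1_{X_0}$ converges a.e.\ to an invariant function $\tilde f$, and $\int_Bf\,dm=\int_{B\cap X_0}\tilde f\,dm$ for every invariant set $B$. The ratios $S^zf/S^z1_{X_0}$ have the same limit. Now $S^zf/U(z)\to0$ in $L^2(P)$, so \eqref{PZ} gives $P(\tilde f=0)\ge\frac18$. Hence $\tilde f=0$ a.e. It follows that $\int_Bf\,dm=0$ for every invariant $B$ and every $f\in C_c^1$ of mean zero. So $1_B$ is constant, and $T$ is ergodic.

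Finally, the second moment bound with $z=1-\frac1n$ gives $\int_{X_0}(S_n1_{X_0})^2dm\ll a(n)^2$. This is the R\'enyi inequality which defines rational ergodicity \cite[\S3.3]{A}.\qed

\section*{\S5 Tied-down occupation times}

\subsection*{Proof of Theorem S}
\P1 \emph{Strong renewal.} For $0<\delta<1$, Theorem R(i) gives
$$u_n=\frac{a(n+\lfloor\delta n\rfloor)-a(n)}{\lfloor\delta n\rfloor}+O\Big(\frac{\delta a(n)}n\Big).$$
So every limit point of $nu_n/a(n)$ is $\delta^{-1}((1+\delta)^\g-1)+O(\delta)$. Letting $\delta\to0$ proves \eqref{SRT}.

Put $u(n):=\g a(n+1)/(n+1)$, which is positive for all $n\ge0$. Since $a(n)\to\infty$, \eqref{op} gives
\begin{equation}\tag{OSRT}\label{OSRT}
\frac1{u(n)}(\T^n)_{ij}\xrightarrow[n\to\infty]{}m_j(\cdot)1\quad\text{in operator norm on }\B,\ \forall\ i,j .
\end{equation}

\P2 \emph{Multiple correlations.} Let $\phi,\psi,f$ be non-negative with positive integrals; this is enough for \eqref{TD}. For $0=k_0\le k_1\le\dots\le k_p\le k_{p+1}=n$ put $n_l:=k_{l+1}-k_l$ and
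$$I:=\int_X\phi\cdot\prod_{l=1}^pf\circ T^{k_l}\cdot\psi\circ T^n\,dm=m\big(\psi\,\T^{n_p}(f\cdots\T^{n_1}(f\,\T^{n_0}\phi))\big).$$
If $\phi,\psi,f\in C_c^1$, then by \eqref{OSRT} and (B1),
\begin{equation}\label{mult}
I\le C\prod_{l=0}^pu(n_l),\qquad I\sim m(\phi)m(\psi)m(f)^p\prod_{l=0}^pu(n_l)\quad\text{as }\min_ln_l\to\infty .
\end{equation}
Now $I$ is monotone in $\phi,\psi,f$, and a non-negative function in $\mathcal R$ lies between non-negative functions in $C^1_c$ with arbitrarily close integrals. So \eqref{mult} holds for $\phi,\psi,f\in\mathcal R$.

\P3 \emph{Moments.} Let $P_n$ be the probability with density proportional to $\phi\cdot\psi\circ T^n$. By \eqref{mult} with $p=0$, its normalizing constant is asymptotic to $m(\phi)m(\psi)u(n)$. We claim that for $t_1,\dots,t_p\in[0,1]$,
\begin{equation}\label{mom}
\int\prod_{l=1}^p\Psi_{n,f}(t_l)\,dP_n\xrightarrow[n\to\infty]{}(\g\,m(f))^p\int_{\prod_l[0,t_l]}\ \prod_{l=0}^p\big(s_{(l+1)}-s_{(l)}\big)^{\g-1}ds .
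\end{equation}
Here $s_{(1)}\le\dots\le s_{(p)}$ are the ordered coordinates of $s$, with $s_{(0)}=0$ and $s_{(p+1)}=1$.

To see this, expand the product of the Birkhoff sums into terms $I$, and fix $\delta<1/(p+1)$. In each term the largest gap $n_l$ is at least $n/(p+1)$, so its factor $u(n_l)$ is $O(u(n))$. Summing over the other gaps, we find that the terms with some gap at most $\delta n$ contribute
$$O\big(u(n)\,a(\lceil\delta n\rceil)\,a(n)^{p-1}\big)=O\big(\delta^\g u(n)a(n)^p\big).$$
In the remaining terms, $u(n_l)\sim(n_l/n)^{\g-1}u(n)$ uniformly. Since $u(n)/a(n)\sim\g/n$, these terms give Riemann sums for the integral in \eqref{mom}, restricted to gaps exceeding $\delta$. Letting $\delta\to0$ proves the claim.

\P4 \emph{The limit.} When all $t_l=1$, the right side of \eqref{mom} is
$$(\g\,m(f))^p\,p!\;\Gamma(\g)^{p+1}/\Gamma((p+1)\g).$$
So the limiting moments have an entire exponential generating function and determine the finite dimensional distributions.

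To identify them, take the renewal shift with lifetime distribution proportional to $k^{-1-\g}$. It satisfies the strong renewal theorem \cite{Do}. By \cite[Proposition E]{AS}, the normalized occupation time process of its base, conditioned on visits at times $0$ and $n$, converges in law to $\mathfrak w_\g$. By the renewal property, \eqref{mult} holds for this shift with $\phi=\psi=f$ the indicator of the base, and hence so does \eqref{mom}. All moments are bounded in $n$, so they converge to those of $\mathfrak w_\g$.

Thus the right side of \eqref{mom} is $\mathbb E\big(\prod_lm(f)\mathfrak w_\g(t_l)\big)$. Under $P_n$, the process $\Psi_{n,f}$ therefore converges to $m(f)\mathfrak w_\g$ in finite dimensional distributions, and so in $D_{\uparrow,1}$. This is \eqref{TD}.

\P5 \emph{The unconditioned limit.} Repeat \P2--\P4 for arbitrary $t_l\ge0$, with $\psi$ and the last gap omitted. The limiting moments are again the same as for the renewal shift, whose occupation time process converges to $\mathfrak m_\g$ \cite{Bi}. This proves the last assertion when $f$ and the initial density are in $C^1_c$. It extends to all densities by approximation in $L^1$, and to all $f$ by Hopf's ratio theorem. The latter applies by Theorem R, since $a(n)\to\infty$.\qed

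\section*{\S6 The local limit theorem}

In this section we prove Theorem G. Put $\g:=1-\frac{d+\beta}2$, $N:=\sqrt n$ and
$$B_N:=N^db(N),\qquad\Omega(x):=\omega(x/|x|)\,|x|^\beta,\qquad\Omega_N(x):=\frac{w_{\lfloor Nx\rfloor}}{b(N)}.$$
Note that $|\beta|<d$. Fix $\beta'\in(|\beta|,d)$. We have $\Omega_N\to\Omega$ off the origin, and Potter's bounds give
\begin{equation}\label{potter}
\Omega_N(x)^{\pm1}\le C\max\big\{(|x|\vee N^{-1})^{-\beta'},\ |x|^{\beta'}\big\}.
\end{equation}
By dominated convergence, $\Omega_N^{\pm1/2}\to\Omega^{\pm1/2}$ in $L^2_{\rm loc}(\R^d)$, and
$$Z_n\sim\mathcal ZB_N,\qquad\text{where }\ \mathcal Z:=\int_{\R^d}\Omega(x)e^{-\Sigma^{-1}x\cdot x/2}dx .$$

\subsection*{The limiting equation}
Let $\mathcal H$ be the space of $F\in W^{1,1}_{\rm loc}(\R^d)$ with $\int\Omega(|F|^2+|\nabla F|^2)<\infty$. Since $|\beta|<d$, $\Omega$ is a Muckenhoupt $A_2$ weight, so $C_c^\infty(\R^d)$ is dense in $\mathcal H$ \cite{Ki}. Put
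$$p_t(x):=\mathcal Z^{-1}t^{\g-1}e^{-\Sigma^{-1}x\cdot x/2t}.$$

\begin{lem}\label{limit}
For $\lambda>0$, the continuous function $F^\lambda:=\int_0^\infty e^{-\lambda t}p_t\,dt$ is the only $F\in\mathcal H$ such that
\begin{equation}\label{pde}
\lambda\int\Omega F\chi+\frac12\int\Omega\,\Sigma\nabla F\cdot\nabla\chi=\chi(0)\qquad\forall\ \chi\in C_c^\infty(\R^d).
\end{equation}
\end{lem}

\begin{proof}
Uniqueness follows from the density of $C_c^\infty$. By scaling, the $L^2(\Omega)$ norms of $p_t$ and $\nabla p_t$ are multiples of $t^{(\g-1)/2}$ and $t^{\g/2-1}$. These are integrable at $0$, so $F^\lambda\in\mathcal H$.

Since $\Omega$ is homogeneous, $\int\Omega p_t\chi=\int\Omega(x)p_1(x)\chi(\sqrt t\,x)\,dx$. This tends to $\chi(0)$ as $t\to0$, and its derivative in $t$ is
$$\frac1{2t}\int\Omega\,p_t\;x\cdot\nabla\chi=-\frac12\int\Omega\,\Sigma\nabla p_t\cdot\nabla\chi .$$
Taking Laplace transforms gives \eqref{pde}.
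\end{proof}

\subsection*{Proof of Theorem G}
\P1 \emph{Poincar\'e inequalities.} Let $g_{[l]}$ be the average of $g$ over $[2^l,2^{l+1})^d\cap\Z^d$. On the cube $[2^l,2^{l+2})^d$ the weights are comparable to $b(2^l)$. So the Poincar\'e inequality on this cube gives
$$|g_{[l+1]}-g_{[l]}|^2\le C\,\frac{4^l}{B_{2^l}}\,\E(g).$$
The function $N^2/B_N$ is regularly varying with index $2\g>0$. Summing over scales, we obtain
\begin{equation}\label{poin}
|g_0-g_{[l]}|^2\le C\,\frac{4^l}{B_{2^l}}\,\E(g).
\end{equation}
Also $|g_{[l]}|^2\le C\langle g,g\rangle/B_{2^l}$. Taking $2^l\asymp N$ shows that $\Lambda_{1/n}\ll n/B_N$.

When $d=1$ we have in addition
\begin{equation}\label{one}
|g_i-g_k|^2\le\E(g)\sum_{k\le j<i}w_j^{-1}\qquad(k<i).
\end{equation}
With \eqref{potter}, this gives $\Lambda_{1/n}(i)\ll n/B_N$ uniformly in $|i|\le AN$.

\P2 \emph{Weak convergence of the Green function.} Fix $\lambda>0$, let $z=e^{-\lambda/n}$, and put
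$$F_n(x):=\frac{B_N}nG_z(\lfloor Nx\rfloor),\qquad H_n(x):=\frac{B_N}n\,N\,(\nabla G_z)_{\lfloor Nx\rfloor}.$$
By \eqref{Gbd} and \P1, $\|G_z\|_{1/n}^2\ll n/B_N$. This says that $\int\Omega_N(|F_n|^2+|H_n|^2)$ is bounded.

Pass to a subsequence along which $\sqrt{\Omega_N}F_n$ and $\sqrt{\Omega_N}H_n$ converge weakly in $L^2$, and write the limits as $\sqrt\Omega F$ and $\sqrt\Omega H$. Since $\Omega_N^{-1/2}\to\Omega^{-1/2}$ in $L^2_{\rm loc}$, we have $F_n\to F$ and $H_n\to H$ as distributions. As $H_n$ is the difference quotient of $F_n$ with step $1/N$, it follows that $H=\nabla F$ and $F\in\mathcal H$.

For real $\chi\in C_c^\infty(\R^d)$, take $g'_j=\chi(j/N)$ in \eqref{green}. Then $(1-z)\langle G_z,g'\rangle\to\lambda\int\Omega F\chi$. Moreover,
$$\mathcal A_z(\nabla G_z,\nabla g')=\int\sqrt{\Omega_N(x)}\,H_n(x)\cdot\overline{(A_z^*y^n)_{\lfloor Nx\rfloor}}\;dx,\qquad y^n_j:=N\sqrt{\frac{w_j}{b(N)}}\;\nabla g'_j .$$
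The step functions $y^n_{\lfloor Nx\rfloor}$ converge in $L^2$ to $y:=\sqrt\Omega\,\nabla\chi$. We claim that
$$(A_z^*y^n)_{\lfloor Nx\rfloor}\to\tfrac12\Sigma y\quad\text{in }L^2.$$
The operators $A_z^*$ are uniformly bounded on $\ell^2$. So it suffices to check the claim when $y$ is continuous with compact support in $\R^d\setminus\{0\}$ and $y^n_j=y(j/N)$. In that case
$$(A_z^*y^n)_j=\sum_kA_z(j+k,j)^*\,y\big(\tfrac{j+k}N\big).$$
The coefficients are $O(\theta^{|k|})$. They tend to $A_1^\circ(k,0)^*$ as $|j|\to\infty$ and $z\to1$, because the potential is flat at infinity. The claim now follows from Lemma \ref{coef}(d).

Hence $F$ satisfies \eqref{pde}. By Lemma \ref{limit}, $F=F^\lambda$, and the convergence holds along the full sequence.

\P3 \emph{Pointwise convergence.} Fix $\delta>0$ and choose $l$ with $\delta\le2^l/N<2\delta$. By \eqref{poin}, $F_n(0)$ differs by $O(\delta^\g)$ from the average of $F_n$ over $[2^l/N,2^{l+1}/N)^d$. By \P2, this average differs from that of $F^\lambda$ by $o(1)$. Since $F^\lambda$ is continuous at $0$, we obtain $F_n(0)\to F^\lambda(0)$.

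When $d=1$, \eqref{one} gives $|F_n(x)-F_n(x')|^2\ll\int_{x-1/N}^{x'}\Omega_N^{-1}$ for $x<x'$. So the $F_n$ are asymptotically equicontinuous on bounded sets, and $F_n\to F^\lambda$ locally uniformly.

\P4 \emph{Inversion.} Let $i_n/N\to x$, with $i_n=0$ if $d=2$. By \P3 and Proposition \ref{res},
$$\frac{B_N}n\sum_ke^{-\lambda k/n}q_k(i_n)\to\int_0^\infty e^{-\lambda t}p_t(x)\,dt\qquad\forall\ \lambda>0 .$$
Since $q_k\ge0$, the continuity theorem for Laplace transforms gives
$$\frac{B_N}n\sum_{n\le k<(1+\delta)n}q_k(i_n)\to\int_1^{1+\delta}p_t(x)\,dt .$$
By \eqref{Gbd}, Lemma \ref{transfer} and \P1, $|q_{k+1}(i_n)-q_k(i_n)|\ll1/(nB_N)$ for $n\le k\le2n$. Letting $\delta\to0$, we conclude that $B_Nq_n(i_n)\to p_1(x)$. That is,
\begin{equation}\label{qn}
Z_n\,q_n(i_n)\to e^{-\Sigma^{-1}x\cdot x/2}.
\end{equation}
In particular $u_n\sim1/Z_n$. This sequence is $(\g-1)$-regularly varying, so $a(n)$ is $\g$-regularly varying.

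\P5 \emph{Proof of \eqref{LLT}.} Let $d=1$ and $|i|\le AN$. By Proposition \ref{res}, Lemma \ref{transfer} and \P1,
$$Z_n\big\|(\T^n\phi)_i-m(\phi)q_n(i)\big\|\ll\big(1+w_i^{-1/2}\big)\Big(\frac{b(N)}N\Big)^{1/2}.$$
By \eqref{potter}, both $b(N)$ and $b(N)/w_i$ are $O(N^{\beta'})$, with $\beta'<1$. So the right side tends to $0$ uniformly in $i$. Since $|m_i(\psi h)|\le Cw_i\|\psi\|_{C^1}\|h\|$ for $h\in\B$, \eqref{LLT} follows from \eqref{qn}.\qed

\section*{\S7 Appendix}

\subsection*{Billiards under small forces}
Demers and Zhang \cite{DZ} construct a completion $\B$ of $C^1(M)$ and a weak norm $|\cdot|_*$. Both norms are built from suprema of integrals over short stable curves, or pairs of nearby curves. On functions, the transfer operators, multiplication and integration have their usual meaning.

Consider a finite horizon table on a flat torus, and the billiard maps produced by speed preserving forces which are small in $C^2$. Let $\mathcal L$ be the transfer operator of such a map with respect to $\cos\varphi\,dr\,d\varphi$. We use the following results of \cite[\S\S2.2, 2.3, 4]{DZ}.
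\begin{itemize}
\item These maps satisfy the hypotheses (H1)--(H5) of that paper. The constants involved depend only on bounds for the force, the free paths, and the curvatures and $C^3$ norms of the scatterers.
\item There are $C,\eta\ge1$ and $\varsigma<1$, depending only on the constants in (H1)--(H5), such that for all $n\ge0$,
\begin{equation}\tag{LY}\label{LY}
|\mathcal L^nh|_*\le C\eta^n|h|_*,\qquad\|\mathcal L^nh\|\le C\varsigma^n\|h\|+C\eta^n|h|_* .
\end{equation}
\item As the force tends to $0$, $\mathcal L$ tends to the unforced operator, in the norm of operators from $\|\cdot\|$ to $|\cdot|_*$.
\end{itemize}
The geometric bounds in the first item are unchanged on passing to a finite cover of the table. So \eqref{LY} holds with the same constants on all finite covers. Each stable curve lies in one cell, so the norms on a cover agree, up to a factor $2$, with the maxima of the norms over its cells.

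\subsection*{Proof of Proposition \ref{facts}}
Property (B1) is a standard feature of these spaces; see \cite[\S3]{DZ} and \cite[\S3]{DPZ}. Property (B4) concerns only the periodic gas. It consists of the spectral gap of the Sinai billiard and the aperiodicity of the cell change \cite{SV}, in the form established on $\B$ in \cite[\S3]{DPZ}. For $d=1$ one uses the frequencies $(t,0)$.

For (B2) and (B3), parametrize trajectories by arclength. Their unit tangent $p$ then satisfies
$$p'=F-(F\cdot p)p,\qquad F:=\nabla\log v .$$
So $T$ is also the collision map for a speed preserving force of size $O(\e)$ in $C^2$. By compactness and the finite horizon condition, free paths are uniformly bounded for small $\e$. This gives $R$.

Fix a cell $i$ and $N\ge1$. Choose a ball of radius $O(N)$ containing all trajectories of $N$ collisions which start within $RN$ cells of $i$. Multiply $F$ by a cutoff function which equals $1$ on this ball, vanishes at distance $1$ from it, and has $C^2$ norm bounded independently of $N$. The resulting force descends to a finite cover of the table, of a size depending only on $N$. Its transfer operator $\mathcal L$ satisfies
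$$(\T^Nh)_i=\frac{w_i}{v_i}\Big(\mathcal L^N\Big(\frac v{w_i}\,\tilde h\Big)\Big)_i,$$
where $\tilde h$ is the restriction of $h$ to the cells within $RN$ of $i$.

If $\e N$ is small, the functions $(v/w_i)^{\pm1}$ have $C^1$ norm at most $2$ on these cells. So \eqref{LY} and (B1) give (B3). With $N=1$ they give the bounds in (B2).

Finally, for $N=1$ the cover is fixed. Both the force and $v/w_i-1$ are then controlled by the derivatives of $\log v$ within a bounded distance of the cell $i$. The third result quoted above therefore gives the closeness in (B2).\qed

\end{document}
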